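\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{satz}[theo]{Proposition}
\newtheorem{folg}[theo]{Corollary}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ccc}{\mathbb{C}}
\newcommand{\lag}{\mathfrak{g}}
\newcommand{\lah}{\mathfrak{h}}
\newcommand{\lak}{\mathfrak{k}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title{The holonomy groups of closed and of complete Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The restricted holonomy group of an indecomposable Lorentzian manifold with a parallel lightlike line belongs to one of four types, and its $SO(n)$--projection $G$ is a Riemannian holonomy group. We show that on a closed manifold the two coupled types never occur. The group is then $G\ltimes\rr^n$ or $(\rr^+\times G)\ltimes\rr^n$, and all of these are realised. In particular the restricted holonomy group of every closed Lorentzian manifold is closed. In contrast, all groups of all four types are realised by geodesically complete metrics on $\rr^{n+2}$. We also give a short proof, without case distinctions by root systems, that $G$ is a Riemannian holonomy group.
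\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By the theorem of de Rham and Wu \cite{wu}, the holonomy algebra of a Lorentzian manifold is the sum of a Riemannian holonomy algebra and an indecomposable Lorentzian one, $\lah$. If $\lah$ is irreducible, it is the full Lorentz algebra \cite{do}. Otherwise it preserves a lightlike line and lies in $(\rr\oplus\so(n))\ltimes\rr^n$. B\'erard-Bergery and Ikemakhen \cite{bbi} divided these algebras into four types. In the types 1 and 2, $\lah$ is determined by its projection $\lag$ to $\so(n)$. In the types 3 and 4, the centre of $\lag$ is coupled to the $\rr$-- or the $\rr^n$--component, and the corresponding group need not be closed.

Leistner \cite{l03} proved that $\lag$ is a Riemannian holonomy algebra if it is unitary or has simple irreducible components, and he removed these hypotheses in \cite{l07}. Galaev \cite{g06} constructed a metric for each algebra on the resulting list. This completed the local classification.

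In Riemannian geometry the global classification agrees with the local one, since every holonomy algebra occurs on a closed manifold. In Lorentzian geometry only partial results were known. The uncoupled types can be built from Riemannian manifolds, including closed ones \cite{laerz,bll}. Globally hyperbolic examples are due to Baum and M\"uller \cite{bm} and to Bazaikin \cite{baz}. Leistner and Schliebner \cite{ls} asked whether Galaev's metrics are complete. Schliebner \cite{sch} raised the question whether there are complete metrics of coupled type at all, and found some of type 4 with abelian $\lag$.

Here we settle both the closed and the complete case. Let $\lah\subset(\rr\oplus\so(n))\ltimes\rr^n$ be indecomposable, $n\ge1$. We prove the following.
\begin{description}
\item[Closed manifolds (theorem \ref{closed}):] {\em $\lah$ is the holonomy algebra of a closed Lorentzian manifold if and only if $\lag$ is a Riemannian holonomy algebra and $\lah$ equals $\lag\ltimes\rr^n$ or $(\rr\oplus\lag)\ltimes\rr^n$.}
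\item[Complete manifolds (theorem \ref{complete}):] {\em $\lah$ is the holonomy algebra of a geodesically complete Lorentzian metric on $\rr^{n+2}$ if and only if $\lag$ is a Riemannian holonomy algebra.}
\end{description}
So on a closed manifold the conclusion of \cite{l03,l07} extends from the projection $\lag$ to the whole holonomy algebra. We assume neither completeness nor the existence of a parallel vector field. As a consequence, the theorem of Borel and Lichnerowicz that restricted Riemannian holonomy groups are closed also holds for closed Lorentzian manifolds (corollary \ref{bl}).

The first section recalls the algebraic background. It includes a short proof of Leistner's theorem. The statement is known, but a direct proof was asked for in \cite{l03} and again in \cite{g15}. In the second section we show that a coupling forces one component of the curvature to grow linearly along certain curves. The third section is the main part of the paper. There we show that this growth is impossible on a closed manifold. The last section contains the complete metrics.

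Our results concern the identity component of the holonomy group; for the other components see \cite{bll}. We leave open whether the complete metrics can in addition be chosen globally hyperbolic.

\section{Indecomposable Lorentzian holonomy and weak-Berger algebras}

\subsection{Basic properties}

Manifolds are smooth and connected, and {\em closed} means compact without boundary. We write $\la\cdot,\cdot\ra$ for the metric, $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$ and $R(U,V,W,Z)=\la R(U,V)W,Z\ra$.

Let $\rr^{1,n+1}=\rr p\oplus E\oplus\rr q$, where $E=\rr^n$ is Euclidean and $p,q\perp E$ are lightlike with $\la p,q\ra=1$. An element $(a,A,x)$ of $(\rr\oplus\so(n))\ltimes\rr^n$ acts by
\[p\mapsto ap,\qquad e\mapsto Ae+\la x,e\ra p\quad(e\in E),\qquad q\mapsto -aq-x .\]

\begin{theo}[\cite{bbi}]\label{types}
Let $\lah\subset(\rr\oplus\so(n))\ltimes\rr^n$, $n\geq1$, be indecomposable, with projection $\lag$ to $\so(n)$. Then $\lah$ is of one of the following types.
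\begin{enumerate}
\item $\lah=(\rr\oplus\lag)\ltimes\rr^n$.
\item $\lah=\lag\ltimes\rr^n$.
\item $\lah=\{(\varphi(A),A,x)\mid A\in\lag,\ x\in E\}$, where $\varphi:\lag\to\rr$ is linear, non-zero and vanishes on $[\lag,\lag]$.
\item $\lah=\{(0,A,x+\psi(A))\mid A\in\lag,\ x\in N\}$, where $N\subsetneq E$, $\lag\subset\so(N)$, and $\psi:\lag\to N^\perp$ is linear, surjective and vanishes on $[\lag,\lag]$.
\end{enumerate}
\end{theo}

For a subalgebra $\lag\subset\so(E)$ let $\K(\lag)$ be the space of algebraic curvature tensors with values in $\lag$, and let
\[\B(\lag)=\{Q\in E^*\otimes\lag\mid \la Q(x)y,z\ra+\la Q(y)z,x\ra+\la Q(z)x,y\ra=0\}.\]
One calls $\lag$ a {\em Berger algebra} if it is spanned by the values of $\K(\lag)$, and a {\em weak-Berger algebra} if it is spanned by those of $\B(\lag)$. Berger algebras are weak-Berger, since $R(x,\cdot)\in\B(\lag)$ for $R\in\K(\lag)$.

The Berger subalgebras of $\so(n)$ are exactly the Riemannian holonomy algebras. Each of them occurs on a closed Riemannian manifold, namely on a product of a torus, compact symmetric spaces and the Ricci-flat manifolds of Yau, Beauville and Joyce. The corresponding connected groups are compact. For these facts see \cite{besse,joyce}.

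Decompose $E=E_0\oplus E_1\oplus\dots\oplus E_r$ orthogonally, where $E_0$ is the space of vectors annihilated by $\lag$ and the other summands are irreducible. Let $Q\in\B(\lag)$, $x\in E_j$ and $y,z\in E_i$ with $i\ne j$. Then the cyclic identity gives $\la Q(x)y,z\ra=0$. Hence
\begin{equation}\label{block}
Q(E_0)=0,\qquad Q(E_j)\subset\lag_j:=\lag\cap\so(E_j).
\end{equation}
So a weak-Berger algebra is the direct sum of the irreducible weak-Berger algebras $\lag_j$ (see \cite{bbi,l03}).

Now let $(M,h)$ be a Lorentzian manifold with a parallel lightlike line bundle $\Xi$. The integral manifolds of $\Xi^\perp$ will be called {\em leaves} and those of $\Xi$ {\em lines}. The {\em screen bundle} $S=\Xi^\perp/\Xi$ inherits a Euclidean metric and a metric connection. Its curvature is denoted by $R^S$, and its holonomy algebra is the $\so(n)$--projection $\lag$ of the holonomy algebra of $M$. We write $[X]\in S$ for the class of $X\in\Xi^\perp$, omitting the brackets when no confusion is possible.

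\begin{lem}\label{basic}
For $p\in\Xi$, $X,X'\in\Xi^\perp$ and $U\in TM$ we have
\[R(p,X)=0,\qquad R^S(U,p)=0,\qquad R(X,X')p=0.\]
The map $[X]\mapsto R^S(U,X)$ belongs to $\B(\lag)$, and $\lag$ is a weak-Berger algebra.
\end{lem}

\begin{proof}
Since $\Xi$ is parallel, $R(p,X,U,V)=\la R(U,V)p,X\ra=0$. By the Bianchi identity the cyclic sum of $R(U,X,X',X'')$ over $X,X',X''\in\Xi^\perp$ vanishes. For $X=p$ this gives $R^S(U,p)=0$, and the third identity follows by pair symmetry. Every value of $R^S$ has the form $R^S(U,X)$, because $\Xi^\perp$ has codimension one. The last assertion now follows from the Ambrose--Singer theorem.
\end{proof}

\subsection{Weak-Berger algebras are Berger algebras}

The following theorem is due to Leistner \cite{l03,l07}. We prove it by a Casimir computation of the kind familiar from Weitzenb\"ock formulas (cf.\ \cite{sw}).

\begin{theo}\label{leistner}
Every weak-Berger algebra $\lag\subset\so(E)$ is a Berger algebra, and hence a Riemannian holonomy algebra.
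\end{theo}

\begin{proof}
By (\ref{block}) we may assume that $\lag\neq0$ is irreducible. Identify $\so(E)$ with $\Lambda^2E$ so that $\la A,x\wedge y\ra=\la Ax,y\ra$. Then $\K(\lag)$ is the kernel of the exterior product $S^2\lag\to\Lambda^4E$, and $\B(\lag)$ is the kernel of
\[\partial:E\otimes\lag\to\Lambda^3E,\qquad x\otimes A\mapsto x\wedge A.\]
Let $(T_a)$ be an orthonormal basis of $\lag$ adapted to the centre and the simple ideals. Put $\varepsilon(x\otimes A)=Ax$ and $\Omega(x\otimes A)=-\sum_aT_ax\otimes[T_a,A]$. We have
\begin{align*}
\la x\wedge A,y\wedge B\ra&=\la x,y\ra\la A,B\ra-\la Ay,Bx\ra\\
&=\la x,y\ra\la A,B\ra+\la[A,B]x,y\ra-\la Ax,By\ra,
\end{align*}
which means
\begin{equation}\label{casimir}
\partial^*\partial=1-\Omega-\varepsilon^*\varepsilon .
\end{equation}
In terms of the non-negative Casimir operators $C=-\sum_aT_a^2$ we have $2\Omega=C_{E\otimes\lag}-C_E\otimes1-1\otimes C_\lag$. Let $I\subset E\otimes\lag$ be the $E$--isotypic component.

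{\em Case 1: There is a non-zero $Q\in\B(\lag)\cap I$.} On $I$ we have $2\Omega=-1\otimes C_\lag$. So (\ref{casimir}) gives
\[(1+\tfrac12\,1\otimes C_\lag)Q=\varepsilon^*x=-\sum_aT_ax\otimes T_a,\qquad x:=\varepsilon Q.\]
Hence $x\ne0$ and $Q=-\sum_a\gamma_aT_ax\otimes T_a$, where the numbers $\gamma_a$ are positive and constant on each of the ideals. The equation $\partial Q=0$ says that $x$ lies in the kernel of the invariant $4$--form $\sum_a\gamma_aT_a\wedge T_a$. By irreducibility this form vanishes. Thus $\sum_a\gamma_aT_a\otimes T_a$ belongs to $\K(\lag)$, and its values span $\lag$.

{\em Case 2: $\B(\lag)\subset I^\perp$.} Then $\varepsilon=0$ on $\B(\lag)$, and so $\Omega=1$ there. Since $\lag$ is weak-Berger, $\Omega$ has the eigenvalue $1$ on $E\otimes\mathfrak s$ for every non-zero ideal $\mathfrak s$. In particular the centre is trivial.

Let $\mathfrak s$ be a simple ideal. In a tensor product of two irreducible modules the Casimir operator is largest on the Cartan product. So the largest eigenvalue $t\ge1$ of $\Omega$ on $(E\otimes\mathfrak s)^\ccc$ is attained on some $x\otimes A$, where $x\in E^\ccc$ is a highest weight vector and $A$ is a highest root vector of $\mathfrak s^\ccc$. As $Ax=0$, equation (\ref{casimir}) gives
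\[|x\wedge A|^2=(1-t)|x|^2|A|^2\le0\]
for the Hermitian norms. Hence $A=x\wedge y$ for some $y$. Then $A\wedge A=0$, i.e.\ $A\otimes A\in\K(\lag)^\ccc$. The ideal spanned by the values of $\K(\lag)$ therefore contains $\mathfrak s$.
\end{proof}

\section{The curvature of manifolds of coupled type}\label{coupled}

In this section the holonomy algebra of $(M,h)$ is $\lah=\lah_0\oplus\lak$, where $\lah_0$ is of type 3 or 4 and $\lak$ is a Riemannian holonomy algebra acting on the orthogonal complement, which may be zero. Such an algebra preserves exactly one lightlike line. The full holonomy group normalises $\lah$, so it preserves this line too, and we obtain $\Xi$ and $S$. We regard $\lak$ as a summand of $\lag$ and extend $\varphi$ or $\psi$ by zero to it.

\subsection{The coupling form}

By Schur's lemma the centre of $\lag_i$ is zero or is spanned by a complex structure $J_i$ of $E_i$, which we extend by zero to $E$. The holonomy group permutes the spaces $E_1,\dots,E_r$ and the finitely many elements $\pm J_i$. After passing to a finite cover we may therefore assume that $\Xi$ is oriented, that $S=S_0\oplus\dots\oplus S_r$ is a parallel splitting, and that the $J_i$ are parallel. The $2$--forms
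\[\rho_i(U,V)=\la R^S(U,V),J_i\ra\]
are closed by the Bianchi identity. By the Ambrose--Singer theorem none of them vanishes identically.

\begin{satz}\label{coupling}
There are a parallel subbundle $D$ with $\Xi\subset D\subset\Xi^\perp$ and $D/\Xi\subset S_0$, a parallel homomorphism $\nu:D\to\Xi$, and constants $c_i$, not all zero, such that the form $\kappa=\sum c_i\rho_i$ satisfies
\begin{equation}\label{kappa}
R(U,V)Y=\kappa(U,V)\,\nu Y\qquad\text{for all }Y\in D.
\end{equation}
In type 3, $D=\Xi$ and $\nu$ is the identity. In type 4, $\Xi$ is spanned by a parallel vector field $p$, and $D=\Xi\oplus\rr Y_0$ for a vector field $Y_0$ whose class in $S$ is parallel. Here $\nu p=0$ and $\nu Y_0=p$.
\end{satz}

\begin{proof}
A linear form on $\lag$ which vanishes on $[\lag,\lag]$ is a combination of the forms $\la\cdot,J_i\ra$. This settles type 3.

In type 4, $\psi(A)$ is the component of $x$ in $E_0\cap(\lah\cap\rr^n)^\perp$, for any $(0,A,x)\in\lah$. Consider an element of the holonomy group which acts by $\lambda>0$ on $\Xi$ and by $\sigma\in O(n)$ on $S$. As it normalises $\lah$, we get $\psi(\sigma A\sigma^{-1})=\lambda\sigma\psi(A)$. The left side equals $\psi(A)$, because $\sigma$ commutes with the $J_i$. Since $\psi\neq0$, it follows that $\lambda=1$ and that $\sigma$ fixes the image of $\psi$ pointwise. So there is a parallel $p$, and a non-zero vector $y$ in this image defines a parallel section of $S_0$. Let $Y_0$ be a lift of it to $\Xi^\perp$. Then $R(U,V)Y_0=\la\psi(R^S(U,V)),y\ra p$, which is (\ref{kappa}).
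\end{proof}

\subsection{Consequences of the Bianchi identities}

We will use without comment that a tensor identity on parallel subbundles may be differentiated covariantly.

\begin{lem}\label{bianchi}
Let $Y\in D$, $X,X'\in\Xi^\perp$, $U,V,W\in TM$ and $c_i\ne0$.
\begin{enumerate}
\item $\rho_i(X,U)$ depends on $X$ only through the $S_i$--component of $[X]$. Moreover $\rho_i(X,X')=0$.
\item $\nabla_Y\rho_i=0$, and $(\nabla_X\rho_i)(X',U)$ is symmetric in $X$ and $X'$.
\item $\nabla^2_{Y,X}=\nabla^2_{X,Y}$ on all tensor fields. Hence, if a tensor field $T$ is parallel along $D$, so is $X\mapsto\nabla_XT$.
\item We have
\begin{equation}\label{growth}
(\nabla_YR)(X,U,V,W)=\la\nu Y,U\ra\,(\nabla_X\kappa)(V,W).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
1.) The first statement follows from lemma \ref{basic} and (\ref{block}). These also give $R^S(Y,U)=0$. Hence
\[\kappa(X,X')\la\nu Y,U\ra=R(X,X',Y,U)=R(Y,U,X,X')=0,\]
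so $\kappa$ vanishes on $\Xi^\perp$. Taking $X$ and $X'$ with classes in $S_i$ we get $\rho_i(X,X')=0$.

2.) By the first point $\rho_i(Y,\cdot)=0$ and $\rho_i(X,X')=0$. Both statements now follow from $d\rho_i=0$.

3.) and 4.) By (\ref{kappa}) and pair symmetry, $R(Y,U,V,W)=\la\nu Y,U\ra\kappa(V,W)$. In particular $R(Y,X)=0$, which gives the third point. Inserting both formulas into the second Bianchi identity for the arguments $Y,X,U$ yields (\ref{growth}).
\end{proof}

\section{Closed Lorentzian manifolds}

Throughout this section $M$ is closed, and boundedness refers to an auxiliary Riemannian metric. Equation (\ref{growth}) says that the curvature, read in a parallel frame, grows linearly along $D$. This is not yet a contradiction, because the parallel frame itself may be unbounded. So we first have to control this frame.

\subsection{Parallel transport along the lightlike lines}

Here we only assume that $\Xi$ is parallel and oriented. Fix a positive section $p_0$ of $\Xi$ and a complement of $\Xi$ in $\Xi^\perp$. Let $\hat\xi$ be the lift of $\xi\in S$ to this complement. Then
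\[\nabla_U\hat\xi=\widehat{\nabla_U\xi}+b(U,\xi)p_0\]
with a bounded tensor $b$. Define a section $w$ of $S$ by $\la w,\xi\ra=-b(p_0,\xi)$, so that
\begin{equation}\label{w}
\nabla_p\hat\xi=\widehat{\nabla_p\xi}-\la w,\xi\ra p\qquad\text{for all }p\in\Xi.
\end{equation}
Along a geodesic $v\mapsto\gamma(v)$ tangent to $\Xi$ we define its {\em drift} $z(v)\in S_{\gamma(v)}$ by $\nabla_{\gamma'}z=w$ and $z(0)=0$. Clearly $z(v)=O(v)$. The next lemma improves this bound. Its proof uses flat surfaces inside the leaves; for manifolds with a parallel lightlike vector field, totally geodesic surfaces were used by Mehidi and Zeghib \cite{mz}.

\begin{lem}\label{drift}
Let $\gamma:[0,\infty)\to M$ be a geodesic with $\gamma'=\mu p_0$, $\mu>0$. If $v_k\to\infty$ and $\inf_k\mu(v_k)>0$, then $z(v_k)/v_k\to0$.
\end{lem}

\begin{proof}
The unit sphere bundle of $S$ is compact. Let $\Phi_t$ be the flow of the vector field on it whose value at $\xi$ is the horizontal lift of $\hat\xi$. Fix $v>0$ and a parallel unit section $\xi(s)$ of $S$ along $\gamma|_{[0,v]}$. Put $\xi(s,t)=\Phi_t(\xi(s))$, and let $f(s,t)\in M$ be its base point. Then $f$ maps into one leaf, $\partial_tf=\hat\xi$ and $\nabla_t\xi=0$.

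The sections $[\partial_sf]$ and $\nabla_s\xi$ of $f^*S$ vanish for $t=0$. By lemma \ref{basic} they satisfy the linear system
\[\nabla_t[\partial_sf]=\nabla_s\xi,\qquad\nabla_t\nabla_s\xi=R^S(\xi,[\partial_sf])\xi .\]
So they vanish identically. Thus $\partial_sf\in\Xi$ and the curves $s\mapsto\xi(s,t)$ are horizontal. They are regular, because $\Phi_t$ is a diffeomorphism. Hence $\partial_sf\ne0$.

By lemma \ref{basic} the bundle $f^*\Xi$ is flat, so $\gamma'$ extends to a parallel section $p=\mu(s,t)p_0$ of it. Write
\[\partial_sf=j\,p,\qquad\nabla_t\partial_tf=\eta\,p .\]
Then $j>0$, $j(s,0)=1$ and $\eta=b(\hat\xi,\xi)/\mu$. As $p$ is parallel, $\partial_t\log\mu$ is bounded. Therefore
\[|\eta(s,t)|\le Ce^{C|t|}/\mu(s,0),\]
where $C$ depends only on $M$ and the choices fixed above.

From $\nabla_t\partial_sf=\nabla_s\hat\xi$ and (\ref{w}) we get $\partial_tj=-\la w,\xi\ra$ at $t=0$. From $R(\partial_tf,\partial_sf)=0$ we get $\partial_t^2j=\partial_s\eta$. So the positive function $\ell(t)=\int_0^vj(s,t)\,ds$ satisfies
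\[\ell(0)=v,\qquad\ell'(0)=-\la z(v),\xi(v)\ra,\qquad\ell''(t)=\eta(v,t)-\eta(0,t).\]
Choose $\xi$ such that $\la z(v),\xi(v)\ra=|z(v)|$. For every $T>0$ we obtain
\[0<\ell(T)\le v-T|z(v)|+C_T\left(\mu(0)^{-1}+\mu(v)^{-1}\right),\]
with $C_T$ independent of $v$. Hence $\limsup_k|z(v_k)|/v_k\le1/T$ for all $T$.
\end{proof}

If $\zeta$ is a section of $S$ which is parallel along $\Xi$, we put $\dv_S\zeta=\sum_a\la\nabla_{e_a}\zeta,e_a\ra$ for an orthonormal basis $(e_a)$ of $S$. This does not depend on how the $e_a$ are lifted. Integrals are taken with respect to the Lorentzian volume.

\begin{lem}\label{ergodic}
Let $O\subset M$ be an open union of lines, and let $p$ be a bounded positive section of $\Xi$ over $O$ with $\nabla_pp=0$.
\begin{enumerate}
\item The flow of $p$ on $O$ is complete. For almost every $m\in O$ the orbit $\gamma$ with $\gamma(0)=m$ admits times $v_k\to\infty$ such that $\gamma(v_k)\to m$ and $z(v_k)/v_k\to0$.
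\item Suppose that $O$ is a union of leaves. If $\zeta$ is a section of $S$ over $O$ such that $\nabla_p\zeta=0$ and both $\zeta$ and $\dv_S\zeta$ are bounded, then $\int_O\dv_S\zeta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1.) The field $p$ is complete, being a bounded multiple of $p_0$. We have $\nabla p=\omega\otimes p$ for a $1$--form $\omega$, and $\dv p=\omega(p)=0$. As $O$ has finite volume, the claim follows from Poincar\'e's recurrence theorem and lemma \ref{drift}.

2.) By (\ref{w}), $\dv\hat\zeta=\dv_S\zeta-\la w,\zeta\ra$, which is bounded. The field $\hat\zeta$ is bounded and tangent to the leaves, so it has a complete flow $\phi_t$ on $O$. Differentiating
\[\operatorname{vol}(O)=\int_O\exp\Big(\int_0^t\dv\hat\zeta\circ\phi_s\,ds\Big)\]
at $t=0$ gives $\int_O\dv\hat\zeta=0$.

The average of $\la w,\zeta\ra$ over an orbit segment $\gamma|_{[0,v]}$ of $p$ is $\la z(v),\zeta\ra/v$. By Birkhoff's theorem these averages converge almost everywhere, and by the first point the limit is zero. Hence $\int_O\la w,\zeta\ra=0$.
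\end{proof}

\subsection{Type 3}

\begin{satz}\label{type3}
In the situation of section \ref{coupled}, if $M$ is closed, then $\lah_0$ is not of type 3.
\end{satz}

\begin{proof}
Suppose that it is. Then $\kappa$ is the curvature of $\Xi$, and it does not vanish identically. By lemma \ref{bianchi} the formula $\la\alpha(X),U\ra=\kappa(X,U)$ defines a section $\alpha\not\equiv0$ of $S^*\otimes\Xi$ which is parallel along $\Xi$. So $O=\{\alpha\ne0\}$ is a union of lines. On $O$ we write
\[\alpha=a\otimes p,\qquad|a|=1,\quad p\text{ positive}.\]
Then $p$ is bounded and $\nabla_pp=0$, so lemma \ref{ergodic} applies.

{\em Step 1: $\alpha$ is parallel along the leaves.} Let $m$, $\gamma$ and $v_k$ be as in lemma \ref{ergodic}. On $O$ let $q_*$ be the lightlike field orthogonal to all $\hat\xi$ with $\la p,q_*\ra=1$. By (\ref{w}) we have $\nabla_pq_*=\hat w$. If $\xi,\xi'$ are parallel sections of $S$ along $\gamma$, then the fields
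\[X=\hat\xi+\la z,\xi\ra p,\qquad X'=\hat\xi'+\la z,\xi'\ra p,\qquad q=q_*-\hat z-\tfrac12|z|^2p\]
are parallel along $\gamma$. By points 2 and 3 of lemma \ref{bianchi}, the number $c=(\nabla_X\kappa)(X',q)$ is constant along $\gamma$. So (\ref{growth}) gives
\begin{equation}\label{linear}
R(X,q,X',q)=cv+\text{const}.
\end{equation}
We estimate the left side at the times $v_k$, at which $p$ and $q_*$ are bounded. Since $R(p,\Xi^\perp)=0$,
\[R(X,q,X',q)=R(X,q_*,X',q_*)-R(X,\hat z,X',q_*)-R(X,q,X',\hat z).\]
By (\ref{growth}), the linear form $R(X,q,X',\cdot)$ on $S$ is parallel along $\gamma$. So the third term is $O(|z|)$. In the first two terms we insert the expressions for $X$ and $X'$. The contributions quadratic in $z$ are multiples of $R(p,q_*,p,q_*)=\kappa(p,q_*)$ and of $R(\hat\xi,\hat z,p,q_*)=\kappa(\hat\xi,\hat z)$, and both vanish by lemma \ref{bianchi}. Hence
\[R(X,q,X',q)(v_k)=O(1+|z(v_k)|)=o(v_k),\]
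and (\ref{linear}) yields $c=0$. Thus $\nabla_X\alpha=0$ for all $X\in\Xi^\perp$ at almost every point of $O$. By continuity this holds on $\overline O$, and it is trivial outside $\overline O$.

{\em Step 2: The contradiction.} By step 1, $O$ is a union of leaves, and $a$ and $p$ are parallel along them. Put $\theta=\la p,\cdot\ra$. Then $\nabla p=s\,\theta\otimes p$ for a function $s$ on $O$. It follows that $d\theta=0$ and $\kappa=ds\wedge\theta$. So $ds=a$ on $\Xi^\perp$. The section $\zeta=\arctan(s)\,a^\sharp$ is therefore bounded and parallel along $\Xi$, and
\[\dv_S\zeta=\frac1{1+s^2}>0 .\]
This contradicts the second point of lemma \ref{ergodic}.
\end{proof}

\subsection{Type 4}

In type 4 the drift in the direction of $Y_0$ need not be sublinear. Instead we absorb it into the first order term of an elliptic inequality.

\begin{satz}\label{type4}
In the situation of section \ref{coupled}, if $M$ is closed, then $\lah_0$ is not of type 4.
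\end{satz}

\begin{proof}
Suppose that it is. Let $p$ and $Y_0$ be as in proposition \ref{coupling}, and let $\theta=\la p,\cdot\ra$, which is parallel. Fix a vector field $q_0$ with $\theta(q_0)=1$ and an index $i$ with $c_i\neq0$, and put $J=J_i$. By lemma \ref{bianchi},
\[\rho_i(X,U)=\alpha(X)\theta(U)\qquad(X\in\Xi^\perp)\]
for a section $\alpha\not\equiv0$ of $S_i^*$. This section is parallel along $D$, and $(\nabla_X\alpha)(X')$ is symmetric in $X,X'\in S$. Put $\delta=\dv_S\alpha^\sharp$. By the third point of that lemma, the restrictions of $\nabla\alpha$ and $d\delta$ to $\Xi^\perp$ are parallel along $D$.

{\em Step 1: A partial Ricci tensor.} For an orthonormal basis $(e_a)$ of $S_i$ let
\[r(U,V)=\sum_aR(e_a,U,V,e_a).\]
This symmetric tensor is well defined because $R(\cdot,\cdot)p=0$. The map $Q=R^S(U,\cdot)$ satisfies the cyclic identity, and its values commute with $J$. So for $X\in S_i$,
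\[\rho_i(U,X)=\tfrac12\sum_a\la Q(X)e_a,Je_a\ra=-\sum_a\la Q(e_a)Je_a,X\ra=r(U,JX).\]
If $[X]\perp S_i$, then $r(U,X)=0$. Together this gives
\begin{equation}\label{ricci}
r(U,X)=\alpha(JX)\,\theta(U)\qquad\text{for all }X\in\Xi^\perp.
\end{equation}
Taking the trace of (\ref{growth}) over $S_i$ we obtain $\nabla_pr=0$ and $\nabla_{Y_0}r=-c_i\delta\,\theta\otimes\theta$. By the third point of lemma \ref{bianchi} it follows that
\begin{equation}\label{dr}
\nabla^2_{Y_0,X}r=-c_i\,d\delta(X)\,\theta\otimes\theta\qquad(X\in\Xi^\perp).
\end{equation}

{\em Step 2: There is a constant $C$ such that}
\begin{equation}\label{ineq}
|d\delta(\alpha^\sharp)|\le C\,|\grad_S|\alpha|^2|\quad\text{on }M.
\end{equation}
Here $\grad_S$ is dual to the differential restricted to $S$. Let $\gamma(t)$, $t\geq0$, be an integral curve of $Y_0$. Let $q$ and $X$ be parallel along $\gamma$, with $q(0)=q_0$ and $[X]=\alpha^\sharp$. The section $y=[q_0-q]$ has covariant derivative $[\nabla_{Y_0}q_0]$, so $|y(t)|\le C_1t$ with $C_1$ independent of $\gamma$. By (\ref{dr}),
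\[(\nabla_Xr)(q,q)=-c_i\,d\delta(\alpha^\sharp)\,t+\text{const},\]
where $d\delta(\alpha^\sharp)$ is constant along $\gamma$. On the other hand, (\ref{ricci}) and the symmetry of $\nabla\alpha$ give
\begin{align*}
(\nabla_Xr)(q,q)&=(\nabla_Xr)(q_0,q_0)-2(\nabla_X\alpha)(Jy)\\
&=(\nabla_Xr)(q_0,q_0)-\la\grad_S|\alpha|^2,Jy\ra.
\end{align*}
The first term on the right depends only on $[X]$, so it is bounded. The norm of $\grad_S|\alpha|^2$ is constant along $\gamma$. Dividing by $t$ and letting $t\to\infty$ we get (\ref{ineq}) with $C=C_1/|c_i|$.

{\em Step 3: $\alpha$ is parallel along the leaves.} Locally, the quotient of a leaf by its lines is a Riemannian manifold with tangent bundle $S$, whose Levi-Civita connection is the one induced on $S$. The form $\alpha$ descends to a closed $1$--form on it, and by (\ref{ricci}) the Ricci tensor vanishes on $S_i$. Bochner's formula and (\ref{ineq}) give
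\[\Delta|\alpha|^2=2|\nabla\alpha|^2+2\,d\delta(\alpha^\sharp)\ge2|\nabla\alpha|^2-2C\,|\grad|\alpha|^2|\]
on this quotient. So $|\alpha|^2$ is a subsolution of $\Delta+\la\beta,\grad\ra$ for a bounded vector field $\beta$. Hopf's strong maximum principle needs no continuity of $\beta$ \cite[Theorem 3.5]{gt}. Therefore, if the restriction of $|\alpha|^2$ to a leaf attains its maximum, then it is constant, and $\alpha$ is parallel along that leaf.

Since $\theta$ is closed, the flow of $q_0$ permutes the leaves, and it does so transitively because $M$ is connected. By compactness the closure of some leaf is a minimal set of the foliation, so this holds for every leaf. Given a leaf $F$, the function $|\alpha|^2$ attains its maximum over $\overline F$ on some leaf $F'\subset\overline F$. Then $\nabla_X\alpha=0$ for $X\in\Xi^\perp$ holds on $F'$, and hence on $\overline{F'}=\overline F$.

{\em Step 4: The contradiction.} By step 3, $\nabla\alpha^\sharp=\theta\otimes\zeta$ for a smooth section $\zeta$ of $S_i$. Differentiating once more gives $\nabla_X\zeta=R^S(X,q_0)\alpha^\sharp$ for $X\in\Xi^\perp$. In particular $\nabla_p\zeta=0$. By (\ref{ricci}),
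\[\dv_S(J\zeta)=\sum_a\la R^S(e_a,q_0)J\alpha^\sharp,e_a\ra=r(q_0,J\alpha^\sharp)=-|\alpha|^2 .\]
Lemma \ref{ergodic} with $O=M$ now yields $\alpha\equiv0$, a contradiction.
\end{proof}

\subsection{Consequences for the holonomy of closed manifolds}

\begin{theo}\label{closed}
Let $\lah\subset(\rr\oplus\so(n))\ltimes\rr^n$, $n\ge1$, be indecomposable, with projection $\lag$ to $\so(n)$. The following are equivalent.
\begin{enumerate}
\item $\lah$ is the holonomy algebra of a closed Lorentzian manifold.
\item $\lah$ is the holonomy algebra of a closed and geodesically complete Lorentzian manifold.
\item $\lag$ is a Riemannian holonomy algebra, and $\lah=\lag\ltimes\rr^n$ or $\lah=(\rr\oplus\lag)\ltimes\rr^n$.
\end{enumerate}
\end{theo}

\begin{proof}
The first statement implies the third by lemma \ref{basic}, theorems \ref{types} and \ref{leistner}, and propositions \ref{type3} and \ref{type4}. The second trivially implies the first.

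To get from the third to the second we use the well-known product construction (cf.\ \cite{bll}). Let $(\Sigma,g)$ be a closed Riemannian manifold with holonomy algebra $\lag$. Let $f<-1$ be a function on $\Sigma$ whose Hessian is non-degenerate at some point. On $T^2\times\Sigma$ consider
\[h=2\,du\,(dv+H\,du)+g,\qquad H=f+\epsilon\cos v,\quad\epsilon\in\{0,1\}.\]
With $p=\partial_v$, $q=\partial_u-H\partial_v$ and vector fields $X$ on $\Sigma$ we have
\[\nabla p=\partial_vH\,du\otimes p,\qquad\nabla X=\nabla^gX+X(f)\,du\otimes p.\]
So the screen bundle has holonomy algebra $\lag$, and
\[R(X,q)=(0,0,\nabla^g_X\grad f),\qquad R(p,q)=(-\epsilon\cos v,0,0).\]
Hence the holonomy algebra is $\lag\ltimes\rr^n$ for $\epsilon=0$, where $p$ is parallel, and $(\rr\oplus\lag)\ltimes\rr^n$ for $\epsilon=1$. The Killing field $\partial_u$ is timelike, and a closed Lorentzian manifold with a timelike Killing field is complete \cite{rs}.
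\end{proof}

\begin{folg}\label{bl}
The restricted holonomy groups of closed Lorentzian manifolds are exactly the products of a connected Riemannian holonomy group with one of the groups
\[SO_0(1,m)\quad(m\ge0),\qquad G\ltimes\rr^n,\qquad(\rr^+\times G)\ltimes\rr^n,\]
where $G\subset SO(n)$ is a connected Riemannian holonomy group. In particular they are closed subgroups of the Lorentz group.
\end{folg}

\begin{proof}
Propositions \ref{type3} and \ref{type4} allow a Riemannian summand $\lak$. So the list follows from the de Rham--Wu decomposition of the holonomy algebra, \cite{do} and the first section. All groups on it are closed, since connected Riemannian holonomy groups are compact. For $m\geq1$ the group $SO_0(1,m)$ is realised by any static metric on $S^1\times T^m$ which has non-zero constant curvature on an open set, and for $m=0$ by a circle. The remaining groups are realised by theorem \ref{closed} and by taking products.
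\end{proof}

\section{Complete metrics of all four types}

We now show that compactness cannot be replaced by completeness in theorem \ref{closed}. Let $\lah$ be of any of the four types, with $\lag$ a Riemannian holonomy algebra. In the types 1, 2 and 3 put $N=E$ and $\psi=0$, so that $N=\lah\cap\rr^n$ in all cases. We modify the metrics of Galaev \cite{g06} by a cut-off in $u$ and by a steep confining potential.

\subsection{The metrics and their holonomy}

Choose smooth families $Q_u\in\B(\lag)$ and $k_u\in E^*$, vanishing for $|u|\ge1$, such that the pairs $(k_u(x),Q_u(x))$, with $u\in\rr$ and $x\in E$, span the projection of $\lah$ to $\rr\oplus\so(n)$. To obtain them, take finitely many elements of $\B(\lag)$ whose values span $\lag$, multiply them by bump functions with disjoint supports, and add. Put $k_u=0$ in the types 2 and 4, and $k_u=\varphi\circ Q_u$ in type 3. In type 1 let $k_u$ be non-zero on a further interval on which $Q_u=0$.

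On $\rr^{n+2}\ni(v,x,u)$ let $x_N$ be the $N$--component of $x$, and set
\[k=k_u(x),\quad B=Q_u(x),\quad A=\tfrac23Bx,\quad\Psi=\la\psi(B),x\ra,\quad W=\exp(|x_N|^4).\]
By (\ref{block}), $k$, $B$ and $A$ depend only on $u$ and $x_N$. We define
\begin{equation}\label{metric}
h=2\,du\,\big(dv+\la A,dx\ra+H\,du\big)+|dx|^2,\qquad H=vk+\Psi-W .
\end{equation}

\begin{satz}\label{hol}
The holonomy algebra of (\ref{metric}) is $\lah$.
\end{satz}

\begin{proof}
We use the frame $p=\partial_v$, $e_j=\partial_j-A_j\partial_v$, $q=\partial_u-H\partial_v$. The cyclic identity gives $\partial_iA_j-\partial_jA_i=2\la Be_i,e_j\ra$. With $Z=\grad_xH-kA-\partial_uA$, the non-zero brackets are
\[[e_i,e_j]=-2\la Be_i,e_j\ra p,\qquad[q,e_j]=Z_jp,\qquad[q,p]=kp.\]
Hence the metric connection with connection form
\[\Gamma=(k\,du,\ B\,du,\ Z\,du-B\,dx)\]
is torsion free, so it is the Levi-Civita connection. The $N^\perp$--component of $Z\,du-B\,dx$ is $\psi(B)\,du$. Thus $\Gamma$ takes values in $\lah$, and the holonomy algebra is contained in $\lah$.

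For $|u|>1$ we have $R(e_j,q)=(0,0,-\partial_j\grad W)$. These elements span $N$ wherever $x_N\ne0$. As $N$ is an ideal of $\lah$, the holonomy algebra contains $N$.

At any point, the $\rr\oplus\so(n)$--component of $R(e_j,q)$ is $(k_u(e_j),Q_u(e_j))$. The corresponding component of $\Gamma$ vanishes along curves on which $x=0$ or $u$ is constant, and every point can be joined to the origin by such curves. So the holonomy algebra and $\lah$ have the same projection to $\rr\oplus\so(n)$. The kernel of this projection on $\lah$ is $N$, and the claim follows.
\end{proof}

\subsection{Completeness and the result}

\begin{satz}\label{geod}
The metric (\ref{metric}) is geodesically complete.
\end{satz}

\begin{proof}
The velocity of a geodesic $\gamma$ is $\pi p+\sum x_j'e_j+u'q$, where $\pi=v'+\la A,x'\ra+Hu'$. From $\Gamma$ we read off
\[u''=ku'^2,\qquad x''+2u'Bx'=u'^2Z,\qquad2\pi u'+|x'|^2=\epsilon,\]
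with a constant $\epsilon$. If $u'$ vanishes somewhere, it vanishes identically. Then $x'$ and $\pi$ are constant, and $\gamma$ is complete.

Otherwise we use $u$ as parameter and denote $d/du$ by a dot. With $\mu=u'^{-2}$ we get
\[\dot\mu=-2k\mu,\qquad\ddot x=Z-k\dot x-2B\dot x,\qquad\dot v=\tfrac12\epsilon\mu-\tfrac12|\dot x|^2-\la A,\dot x\ra-H .\]
Put $K=\frac12|\dot x|^2+\frac12|x|^2+W$ and $F=K-vk$. In the derivative of $F$ the terms with $\grad W$ and with $v\grad k$ cancel, and $\la B\dot x,\dot x\ra=0$. What remains is
\[\dot F=-k|\dot x|^2+\la\dot x,\ x+\grad\Psi-kA-\partial_uA\ra-k\dot v-v\,\partial_uk .\]
Let $\varrho=1+|x_N|$, and let $C$ denote constants independent of $u$. We have
\[|k|+|\partial_uk|\le C\varrho,\qquad|A|+|\partial_uA|\le C\varrho^2,\qquad\varrho^6\le CK,\]
and $\Psi$ is a quadratic form in $x$ with bounded coefficients. Hence
\[|\dot v|\le C(\mu+K+\varrho|v|),\qquad|\dot F|\le C\varrho^2(\mu+K+|v|).\]
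The locally Lipschitz function $\Lambda=3+|F|+|v|+\mu$ satisfies $K\le C\varrho\Lambda$, and therefore $|\dot\Lambda|\le C\varrho^3\Lambda$ almost everywhere. But $\exp(|x_N|^4)\le K\le C\varrho\Lambda$ implies $\varrho^3\le C\log\Lambda$. So
\[|\dot\Lambda|\le C\Lambda\log\Lambda .\]
Thus $\Lambda$ is bounded as long as $u$ is bounded. The same then holds for $\varrho$, $K$, $k$ and $\dot v$, and also for $\log|u'|$, whose $u$--derivative is $k$. Hence $\gamma'$ stays in a compact subset of the tangent bundle as long as $u$ is bounded. Finally, $u$ is monotone and $u'$ is constant for $|u|>1$, so $u$ is bounded on bounded intervals of the affine parameter. Therefore $\gamma$ is complete.
\end{proof}

Combining both propositions with lemma \ref{basic} and theorem \ref{leistner} we arrive at the result.

\begin{theo}\label{complete}
An indecomposable subalgebra of $(\rr\oplus\so(n))\ltimes\rr^n$, $n\geq1$, is the holonomy algebra of a geodesically complete Lorentzian metric on $\rr^{n+2}$ if and only if its projection to $\so(n)$ is a Riemannian holonomy algebra.
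\end{theo}

The algebras $\so(1,m)$ are realised by the universal covers of the anti-de Sitter spaces. Taking products with complete Riemannian manifolds, we see that every Lorentzian holonomy algebra occurs on a simply connected, geodesically complete manifold.

\end{document}
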